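\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zhat}{\widehat{\mathbb{Z}}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
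\theoremstyle{definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{question}[subsubsection]{Question}

\title[Punctured Fargues--Fontaine curves]{\'Etale fundamental groups of punctured Fargues--Fontaine curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the \'etale fundamental group of the complement of $s\geq 1$ closed points in the Fargues--Fontaine curve of a finite extension $E/\Qp$: it is the unique profinite group with exactly $|G|^{s+1}|G|_p^{[E:\Qp]}$ homomorphisms to every finite group $G$. It follows that this group is projective and finitely generated, and that the absolute Galois group of the function field of the curve is a free profinite group. We also prove a Riemann existence theorem comparing the algebraic and adic curves, which answers a question of Bartling.
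\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E/\Qp$ be a finite extension of degree $N$, with absolute Galois group $\Gal_E$, and let $F$ be a complete algebraically closed non-archimedean field containing the residue field of $E$. These data determine a Fargues--Fontaine curve $X$, a Dedekind scheme over $E$ whose closed points have algebraically closed residue fields. We write $K$ for its function field. Fargues and Fontaine \cite[\S8.6]{FF} proved that $\pi_1(X)=\Gal_E$ (see also \cite{Weinstein, Kedlaya}). Our subject is the covers of $X$ that are allowed to branch. They are classified by the groups $\pi_1(X\setminus S)$, for $S$ a non-empty finite set of closed points, and by the inverse limit $\Gal_K$ of these groups.

\begin{example}
If $S$ is a single point, then $X\setminus S$ is the spectrum of a principal ideal domain with unit group $E^\times$. For $E=\Qp$, $F=\mathbb{C}_p^\flat$ and the canonical point, this is Fontaine's ring $B_e=B_{\mathrm{crys}}^{\varphi=1}$. Kummer theory gives $\Hom(\pi_1(X\setminus S),\mathbb{Z}/2)=E^\times/E^{\times 2}$, which has $4$ elements if $p$ is odd and $2^{N+2}$ elements if $p=2$.
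\end{example}

Cohomological computations of this kind do not see non-abelian simple quotients. For a usual curve in characteristic zero one reaches these by comparison with a Riemann surface, but $X$ is not of finite type over any field. To our knowledge, it has not been shown even that $X\setminus S$ has finitely many \'etale covers of each degree. Our main result counts them. For a finite group $G$, write $|G|_p$ for the order of a Sylow $p$-subgroup. All homomorphisms are continuous.

\begin{maintheorem}\label{main.count}
Let $S$ be a set of $s\geq 1$ closed points of $X$. For every finite group $G$,
\[ |\Hom(\pi_1(X\setminus S),G)| = |G|^{s+1}\cdot |G|_p^{N}. \]
\end{maintheorem}

\begin{remark}
The first factor is the answer for a topological torus with $s$ punctures. The second is a non-abelian version of the factor in Tate's local Euler characteristic formula.
\end{remark}

These numbers determine the group, and its basic properties can be read off from them.

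\begin{maincorollary}\label{main.structure}
Let $S$ be a set of $s\geq 1$ closed points of $X$.
\begin{enumerate}
\item If $M$ is a normal subgroup of a finite group $G$, then every homomorphism $\pi_1(X\setminus S)\to G/M$ has exactly $|M|^{s+1}|M|_p^N$ lifts to $G$. In particular, $\pi_1(X\setminus S)$ is projective.
\item The formula of Theorem \ref{main.count} characterizes $\pi_1(X\setminus S)$ among profinite groups. In particular, its isomorphism class depends only on $p$, $N$ and $s$.
\item The minimal number of topological generators of $\pi_1(X\setminus S)$ is $s+1+N$.
\end{enumerate}
\end{maincorollary}

\begin{example}
Since $\Gal_E$ is prosolvable, $X$ has no connected \'etale $A_5$-cover. By M\"obius inversion over the subgroups of $A_5$, the number of connected Galois \'etale covers of $\Spec B_e$ with group isomorphic to $A_5$ is $85$, $64$ and $119$ for $p=2$, $3$ and $5$ respectively, and $19$ for $p\geq 7$.
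\end{example}

\begin{maincorollary}\label{main.free}
The absolute Galois group of $K$ is a free profinite group, of rank equal to the cardinality of $F$.
\end{maincorollary}

For a curve over an algebraically closed field, the analog of Corollary \ref{main.free} is the geometric Shafarevich conjecture, proved by Douady \cite{Douady} in characteristic zero and by Harbater \cite{Harbater95} and Pop \cite{Pop} in general. Harbater \cite{Harbater09} also proved it for real curves without real points. These include the twistor line, the archimedean counterpart of $X$.

\begin{remark}
Fargues \cite[Conjecture 3.9]{Fargues} conjectured that constructible sheaves on $X$ have no cohomology above degree two, and Bartling \cite{Bartling} proved this for torsion prime to $p$. By a standard d\'evissage it is enough to know that $K$ has cohomological dimension at most one, so the general case follows from Corollary \ref{main.free}. We do not address Fargues's conjecture that $K$ is a $C_1$ field.
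\end{remark}

\begin{question}
By Corollary \ref{main.structure}, $\Gal_E$ is the quotient by a single relation of a projective profinite group that depends only on $p$ and $N$. Can this relation be written down explicitly?
\end{question}

\subsection{Proofs}

The proof of Theorem \ref{main.count} has a geometric half and a counting half.

\subsubsection{Sketch of the geometric argument}
We show that the number of covers is finite, that it does not change when the branch points move, and that it obeys the gluing rule of topological surfaces when they collide. As in Hermite's theorem, the starting point is a bound on discriminants: over a disc or an annulus, a cover has a basis whose structure constants and discriminant are controlled by its degree. This allows us to take limits of covers along ultrafilters. The limit of shrinking discs in $X$ is a rigid analytic affine line, where L\"utkebohmert's Riemann existence theorem \cite{Lutkebohmert} applies. The use of ultraproducts to compare valued fields goes back to Ax and Kochen; see \cite{JK} for the perfectoid setting. The connectedness argument that gives finiteness is of the kind used for Drinfeld's lemma in \cite[Lecture 16]{SW}.

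\subsubsection{Sketch of the counting argument}
Consider the cover $y^\ell=t_1/t_2$ of $X$, where $t_1,t_2$ are sections of $\mc{O}(1)$. As $t_1$ tends to $t_2$, it degenerates to $\ell$ copies of $X$ joined by a sphere. As $t_1$ tends to $\alpha t_2$ with $\alpha\in E^\times$, it degenerates to the curve of $E(\alpha^{1/\ell})$ with $\ell-1$ handles attached. The sections of $\mc{O}(1)$ form a connected space, so the two degenerations have the same number of covers. Thus suitably normalized counts are multiplicative in $[E:\Qp]$, and it suffices to find their rate of growth as $E$ increases. That rate can be computed from $\Gal_E$.

The character sums we use are those of Frobenius's formula for surface groups and of Dijkgraaf--Witten theory \cite{DW}. For $p$-groups they have been applied to local fields in \cite{Yamagishi, BG}.

\subsection{The analytic case}
Write $X^{\ad}$ for the adic Fargues--Fontaine curve. In the introduction to \cite{Bartling}, Bartling asks whether every Zariski-constructible sheaf on $X^{\ad}$ comes from $X$. The same limit procedure shows that it does.

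\begin{maintheorem}\label{main.ret}
For every finite set $S$ of closed points, analytification is an equivalence between the finite \'etale covers of $X\setminus S$ and those of $X^{\ad}\setminus S$. Every Zariski-constructible sheaf of $\mathbb{Z}/n$-modules on $X^{\ad}$ is the pullback of a constructible sheaf on $X$.
\end{maintheorem}

\subsection{Outline}
In \S\ref{s.prelim} we recall what we need about the curve and about branched covers. In \S\ref{s.ultra} we construct limits of covers and prove the finiteness, invariance and gluing statements. In \S\ref{s.count} we prove Theorem \ref{main.count} and its corollaries, and in \S\ref{s.analytic} we prove Theorem \ref{main.ret}. The classification of finite simple groups enters only through two results cited for Corollary \ref{main.structure}(3).

\section{Preliminaries}\label{s.prelim}

\subsection{The curve}\label{ss.curve}
Let $\pi$ be a uniformizer of $E$ and $\mathbb{F}_q$ its residue field. Let $k$ be the residue field of $F$, and fix $\varpi\in F$ with $0<|\varpi|<1$. Put $\Ainf=W_{\mc{O}_E}(\mc{O}_F)$, $Y=\Spa(\Ainf)\setminus V(\pi[\varpi])$ and $P_d=\mc{O}(Y)^{\varphi=\pi^d}$. Then $X^{\ad}=Y/\varphi^{\mathbb{Z}}$ and $X=\mathrm{Proj}\bigoplus_{d\geq 0}P_d$. We use the following facts from \cite{FF} and \cite[\S\S II.1--II.2]{FS}.
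\begin{enumerate}
\item The closed points of $X$ are the $\varphi$-orbits of classical points of $Y$. Each non-zero $t\in P_1$ has a single, simple zero on $X$, and this identifies the closed points with the $E$-lines in $P_1$.
\item The classical points of $Y$ are the zeros of the primitive elements of degree one in $\Ainf$, and each is cut out by some $\pi-[a]$ with $0<|a|<1$. Its residue field $C$ is algebraically closed, and the map $F\to C$ sending $\lambda$ to the image $\lambda^\sharp$ of $[\lambda]$ is surjective. We normalize $|\lambda^\sharp|=|\lambda|$.
\item The ring of a connected affinoid open of $Y$ is a principal ideal domain, whose maximal ideals are its classical points.
\item The map $u\mapsto t(u):=\sum_{n\in\mathbb{Z}}\pi^{-n}[u^{q^n}]$ is a bijection from $\{u\in F : |u|<1\}$ to $P_1$.
\item Vector bundles on $X$ and on $X^{\ad}$ form equivalent tensor categories, and the completed local rings at closed points agree.
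\item For $E'/E$ finite, $X\otimes_EE'$ is the Fargues--Fontaine curve of $E'$ and $F$.
\end{enumerate}

\subsection{Charts}

\subsubsection{}
A \emph{chart} is an affinoid open of $Y$ of one of the following two kinds, with a coordinate $\tau$.

The first kind is an annulus $|[\lambda_1]|\leq|\pi|\leq|[\lambda_2]|$, with radii $0<|\lambda_1|<|\lambda_2|<1$ and $\tau=\pi$. Its ring is the completion of $\Ainf[1/\pi[\varpi]]$ for the two multiplicative norms
\[ \Big|\sum_n[a_n]\pi^n\Big|_\rho=\sup_n|a_n|\rho^n,\qquad \rho=|\lambda_1|,|\lambda_2|. \]

For the second kind, fix a classical point $x$, with equation $\xi=\pi-[a]$ and residue field $C$, and put $\tau=\xi$. For $0<|\epsilon|<|a|$ and $0<|\eta|<1$, we take the disc $D(\epsilon)=\{|\xi|\leq|[\epsilon]|\}$ or the annulus $\{|[\epsilon\eta]|\leq|\xi|\leq|[\epsilon]|\}$. These embed in $X^{\ad}$. Their rings of definition are the $[\epsilon]$-adic completions of the domains
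\[ \Ainf[T]/(\xi-[\epsilon]T)\quad\text{and}\quad \Ainf[T,T']/(\xi-[\epsilon]T,\ TT'-[\eta]), \]
whose reductions modulo $[\epsilon]$ are
\begin{equation}\label{eq.truncation}
(\mc{O}_C/\epsilon^\sharp)[T]\quad\text{and}\quad(\mc{O}_C/\epsilon^\sharp)[T,T']/(TT'-\eta^\sharp).
\end{equation}
The second formula with $\eta=1$ describes the circle $|\xi|=|[\epsilon]|$.

\begin{lemma}\label{lem.charts}
Let $A$ be the ring of a chart.
\begin{enumerate}
\item The topology of $A$ is defined by one multiplicative norm if the chart is a disc, and by the maximum of two if it is an annulus. These \emph{Gauss norms} $|\cdot|_\nu$ satisfy $|[\lambda]|_\nu=|\lambda|$, and the $|\tau|_\nu$ are the radii.
\item The ring $A$ is a principal ideal domain, and each maximal ideal is generated by $\tau-[b]$ for some $b\in F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only charts of the second kind need an argument. The rings \eqref{eq.truncation} are free over $\mc{O}_C/\epsilon^\sharp$. Hence every non-zero $f\in A$ can be written $[\lambda]g$, where $g$ lies in the ring of definition and has non-zero image in $k[T]$, $k[T^{\pm1}]$ or $k[T,T']/(TT')$, for a disc, circle or annulus respectively. The topology is defined by $|f|=|\lambda|$. In the first two cases the reduction is a domain, so this norm is multiplicative. In the third, it is the maximum of the norms on the two boundary circles.

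The reductions are connected, so $A$ is principal by \S\ref{ss.curve}(3). At a classical point the value of $\xi$ is $b^\sharp$ for some $b$ with $|b|<|a|$. Then $\xi-[b]$ is primitive of degree one and vanishes at the point, so it generates the maximal ideal.
\end{proof}

\subsection{Branched covers}

\subsubsection{}
A \emph{cover of $(X,S)$} is a normal scheme, finite and flat over $X$, and \'etale away from $S$. These are equivalent to finite \'etale covers of $X\setminus S$. We use the same term over Dedekind rings, rigid curves and opens of $Y$ or $X^{\ad}$. By \S\ref{ss.curve}(5), covers of $(X,S)$ and of $(X^{\ad},S)$ are equivalent, so they can be built by gluing on $X^{\ad}$.

\subsubsection{}\label{sss.root}
We need a version of this notion over more general rings. Fix $n$, and let $e$ be a multiple of $n!$. For a $\mathbb{Q}$-algebra $R$ with elements $t_1,\ldots,t_s$, put
\[ R'=\big(R\otimes_{\mathbb{Q}}\mathbb{Q}(\mu_e)\big)[u_1,\ldots,u_s]/(u_j^e-t_j),\qquad \Delta=\mu_e^s\rtimes\Gal(\mathbb{Q}(\mu_e)/\mathbb{Q}). \]
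Let $\Cov_n(R)$ be the category of $\Delta$-equivariant finite \'etale covers of $\Spec R'$ of degree at most $n$. These are the finite \'etale covers of a root stack, so the category is unchanged if the $t_j$ are multiplied by units.

Suppose $R$ is Dedekind and $t_1\cdots t_s$ is non-zero and squarefree. Then $R'$ is a product of Dedekind domains, and by Abhyankar's lemma $\Cov_n(R)$ is the category of covers of degree at most $n$ branched along $t_1\cdots t_s=0$. At a geometric point of $\Spec R'$ with $t_j=0$, the $j$th copy of $\mu_e$ acts on the fiber. This is the \emph{local monodromy}, that is, the action of the inertia group $\Zhat(1)$.

\subsubsection{}\label{sss.kummer}
The local ring of $X^{\ad}$ at $x$ is a henselian discrete valuation ring with residue field $C$. A small enough disc $D(\epsilon)$ therefore contains $\mu_e(C)$ among its functions, and $\xi^{1/e}$ defines a $\mu_e(C)$-cover of it. This attaches a \emph{Kummer cover} to every finite $\mu_e(C)$-set. Every cover of $(X,S)$ is Kummer on some disc around $x$.

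The cover defined by $\xi^{1/e}$ stays connected over each circle $|\xi|=|[\epsilon]|$, because $T$ is not a proper power in $k[T^{\pm1}]$. Hence the functor from $\mu_e(C)$-sets to covers is fully faithful on every small disc, annulus or circle centered at $x$. In particular, a morphism of Kummer covers over a circle extends uniquely over the disc.

\subsubsection{}\label{sss.lutke}
Over a complete algebraically closed non-archimedean field of characteristic zero, analytification is an equivalence on finite \'etale covers of any variety \cite[Theorem 3.1]{Lutkebohmert}. We use this for $\mathbb{G}_m$, whose covers are Kummer, and for $\mathbb{A}^1\setminus\{b_1,\ldots,b_s\}$. Given a generator of $\Zhat(1)$, the fundamental group of the latter is free on inertia generators $c_1,\ldots,c_s$ corresponding to it. A cover is Kummer for $|T|$ large, where it is described by the action of $c_1\cdots c_s$.

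\section{Deformation via ultraproducts}\label{s.ultra}

\subsection{Bounded bases}

A basis $(e_j)$ of a normed space is \emph{orthogonal} if $\|\sum a_je_j\|=\max|a_j|\,\|e_j\|$ for all scalars $a_j$.

\begin{lemma}\label{lem.orthogonal}
Let $A$ be the ring of a chart, and let $M$ be a finite free $A$-module. For each Gauss norm $|\cdot|_\nu$, let $\|\cdot\|_\nu$ be a norm on $V=M\otimes_A\Frac A$ relative to $|\cdot|_\nu$. If $V$ has a basis that is orthogonal for every $\|\cdot\|_\nu$, then so does $M$.
\end{lemma}
\begin{proof}
Call such a basis \emph{good}. After clearing denominators we have a good basis $e_1,\ldots,e_n$ spanning a submodule $M_0\subseteq M$ of finite colength. It suffices to enlarge $M_0$ when $M_0\neq M$.

In that case the $e_j$ are dependent in $M/\mf{m}M$ for some maximal ideal $\mf{m}$. The coefficients of a relation lift to Teichm\"uller elements, so after rescaling and reordering we have
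\[ e_1+\cdots+e_r\in\mf{m}M\qquad\text{for some } r\geq1. \]
Choose the good basis of $M_0$ so that $r$ is minimal. If $r=1$, divide $e_1$ by a generator of $\mf{m}$. This always happens for a disc, because otherwise we could lower $r$ by replacing the longer of $e_1,e_2$ with $e_1+e_2$.

Suppose the chart is an annulus and $r\geq2$. By Lemma \ref{lem.charts}, $\mf{m}=(\theta-1)$ for a unit $\theta=\tau/[b]$, with $|\theta|_1\leq1\leq|\theta|_2$ and $|\theta|_1<|\theta|_2$. Say that $v$ \emph{dominates} $v'$ if $\|v\|_\nu\geq\|v'\|_\nu$ for $\nu=1,2$. For distinct $j,j'\leq r$, the vector $e_j$ dominates no $\theta^de_{j'}$, since otherwise replacing $e_j$ by $e_j+\theta^de_{j'}$ would lower $r$. It follows that $|\theta|_1<1<|\theta|_2$. Indeed, if $|\theta|_\nu=1$, then whichever of $e_1,e_2$ is longer for $\|\cdot\|_\nu$ would dominate the other times a suitable power of $\theta$.

Thus none of the vectors $\theta^de_j$, for $d\in\mathbb{Z}$ and $j\leq r$, dominates another. List them as $(v_m)_{m\in\mathbb{Z}}$ with $\|v_m\|_1$ strictly decreasing. Then $\|v_m\|_2$ is strictly increasing and $v_{m+r}=\theta v_m$. Set
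\[ f_m=\frac{v_m+v_{m+1}+\cdots+v_{m+r-1}}{\theta-1}. \]
The numerator is congruent to $e_1+\cdots+e_r$ modulo $\mf{m}M$, so $f_m\in M$, while $f_m\notin M_0$. We have $f_{m+1}-f_m=v_m$ and $f_{m+r}=\theta f_m$. Hence $f_1,\ldots,f_r,e_{r+1},\ldots,e_n$ span a module strictly containing $M_0$.

For $\|\cdot\|_1$ the first term of $f_m$ is strictly longer than the others, and for $\|\cdot\|_2$ the last term is. In either case, for $m=1,\ldots,r$, these leading terms are multiples of $e_1,\ldots,e_r$ in some order. So the new basis is good.
\end{proof}

\begin{proposition}\label{prop.bounded}
Let $A$ be the ring of a chart, and let $Q$ be a finite flat, generically \'etale $A$-algebra of degree $n$. Let $H_\nu$ be the completion of $\Frac A$ for $|\cdot|_\nu$, and let $\|\cdot\|_\nu$ be the spectral norm on $Q\otimes_AH_\nu$. Then $Q$ has a basis $(e_j)$ such that, for every $\nu$ and all $a_j\in H_\nu$,
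\[ c^{-1}\max_j|a_j|_\nu\leq\Big\|\sum_ja_je_j\Big\|_\nu\leq\max_j|a_j|_\nu
\quad\text{and}\quad c^{-1}\leq\big|\det\big(\Tr(e_je_{j'})\big)\big|_\nu\leq1. \]
The constant $c$ depends only on $n$, the ratio of the radii, and the numbers $|p|_\nu$.
\end{proposition}
\begin{proof}
A finite-dimensional normed space over a complete field has a basis that is orthogonal up to a factor of $2$, and this property survives small perturbations. By weak approximation, one basis of $Q\otimes_A\Frac A$ has it for all $\nu$. Change the norms by a factor of at most $2$ to make that basis orthogonal, and apply Lemma \ref{lem.orthogonal}. Then rescale each basis vector by a unit $[\lambda]$, or $[\lambda]\tau^d$ for an annulus, so that its spectral norms are at most $1$ and bounded below in terms of the ratio of the radii. This gives the first estimate.

The matrix $(\Tr(e_je_{j'}))$ has entries of norm at most $1$. Given $0\neq y\in Q\otimes_AH_\nu$, choose a factor field on which $\|y\|_\nu$ is attained, and let $y'$ be $y^{-1}$ on that factor and $0$ on the others. Then $\|y'\|_\nu=\|y\|_\nu^{-1}$, and $\Tr(yy')$ is an integer between $1$ and $n$. Expanding $y'$ in the basis gives
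\[ \max_j|\Tr(ye_j)|_\nu\geq c^{-1}|n!|_\nu\|y\|_\nu. \]
So the inverse matrix is bounded as well, and the second estimate follows after increasing $c$.
\end{proof}

\subsection{Ultraproducts of covers}

\subsubsection{}\label{sss.L}
Fix an ultrafilter $\mc{U}$ on a set of indices $i$. A \emph{family} is a collection of objects defined for almost all $i$, and we identify families, or morphisms between them, that agree for almost all $i$.

For a family of Banach rings $A_i$, let $A^{\mc{U}}$ be the ultraproduct, $A^b\subseteq A^{\mc{U}}$ the subring of bounded families, and $\mf{n}\subseteq A^b$ the ideal of families whose norms tend to $0$ along $\mc{U}$. Put $A^*=A^b/\mf{n}$. The pair $(A^b,\mf{n})$ is henselian, by Newton's method in each $A_i$. If the $A_i$ are complete algebraically closed extensions of a fixed non-archimedean field, then so is $A^*$.

Suppose that $A^b$ is a $\mathbb{Q}$-algebra and that $t_1,\ldots,t_s\in A^b$. Finite \'etale covers lift uniquely along henselian pairs, so we obtain a functor
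\[ L\colon\Cov_n(A^*)\simeq\Cov_n(A^b)\longrightarrow\{\text{families of objects of }\Cov_n(A_i)\}. \]
It commutes with fiber products, with increasing $n$ and $e$, and with uniformly bounded families of ring maps. Applied to the evaluation maps at a family of branch points, the last property shows that $L$ preserves local monodromy.

\subsubsection{}\label{sss.situations}
We consider three situations. In each we have, for every $m\geq1$, a family of charts $Z_{i,m}\subseteq Z_{i,m+1}$, and a limit space $Z_\infty=\bigcup_mZ_{\infty,m}$.
\begin{enumerate}
\item[(a)] Let $F_i/F$ be complete algebraically closed extensions. Choose charts of the first kind exhausting $Y$, with inner radii strictly decreasing and outer radii strictly increasing. Let $Z_{i,m}$ and $Z_{\infty,m}$ be the annuli with these radii over $F_i$ and $F^*$. Let $t_1,\ldots,t_s$ be bounded families in the spaces $P_1$ of the fields $F_i$. We require that they define $s$ distinct closed points for each $i$, and also in the limit over $F^*$.
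\item[(b)] Fix $x$, $\xi$ and $C$. Let $\epsilon_i\in F^\times$ tend to $0$, and put $T=\xi/[\epsilon_i]$. Let $Z_{i,m}$ be the disc $|T|\leq|[\varpi]|^{-m}$, and let $Z_{\infty,m}$ be the rigid disc of radius $|\varpi|^{-m}$ over $C^*$. Let $t_j=T-[\beta_j]$, for fixed $\beta_j\in\mc{O}_F$ with distinct images in $k$.
\item[(c)] As in (b), but with the annuli $|[\varpi]|^m\leq|T|\leq|[\varpi]|^{-m}$ and with $s=0$.
\end{enumerate}
Thus $Z_\infty$ is, respectively, the space $Y$ of $F^*$, the analytic affine line over $C^*$, or the analytic $\mathbb{G}_m$ over $C^*$. Write $A_{i,m}$ and $A_{\infty,m}$ for the rings of functions, and $S_i$ and $S_\infty$ for the zeros of $t_1\cdots t_s$. For fixed $m$, the Gauss norms of the $t_j$ are bounded above and away from zero, and the constants of Proposition \ref{prop.bounded} do not depend on $i$.

\begin{lemma}\label{lem.limit-ring}
In each situation, $A_{\infty,m}$ is naturally a closed subring of $A_m^*$, and it contains the image of the restriction map $A_{m+1}^*\to A_m^*$.
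\end{lemma}
\begin{proof}
In (a), the image $F^+$ of $\prod_i\mc{O}_{F_i}$ in $F^*$ is an open bounded valuation subring, and $A_{\infty,m}$ is the completion of $W_{\mc{O}_E}(F^+)[1/\pi[\varpi]]$. The formula for the Gauss norms shows that $W_{\mc{O}_E}(\prod_i\mc{O}_{F_i})\to A_m^*$ factors through $W_{\mc{O}_E}(F^+)$ and extends to an isometry on $A_{\infty,m}$. An element of norm at most $1$ in $A_{i,m+1}$ is a limit of finite sums $\sum[a_n]\pi^n$ of norm at most $1$. On $Z_{i,m}$ the $n$th term of such a sum has norm at most $\delta^{|n|}$, for some $\delta<1$ independent of $i$. So a bounded family is approximated uniformly on $Z_{i,m}$ by sums over a fixed finite range of $n$ with bounded coefficients, and these lie in $A_{\infty,m}$.

In (b) and (c), let $R_i\subseteq A_{i,m}$ be the ring of definition. Then
\[ A_m^*=\Big(R^{\mc{U}}\big/\textstyle\bigcap_d[\varpi]^dR^{\mc{U}}\Big)[1/[\varpi]]. \]
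Since $\epsilon_i\to0$, \eqref{eq.truncation} identifies this with the same construction for the constant family given by the corresponding rigid disc or annulus over $C$. The identification is compatible with restriction. For that family, we conclude by the same truncation of Laurent series in $T$.
\end{proof}

\begin{proposition}\label{prop.los}
In each situation, $L$ induces an equivalence from the covers of $(Z_\infty,S_\infty)$ of degree at most $n$ to the compatible systems, indexed by $m$, of families of covers of $(Z_{i,m},S_i)$ of degree at most $n$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem.limit-ring}, the first category is $\varprojlim_m\Cov_n(A_m^*)$. It therefore suffices to show that $L$ is fully faithful on each $\Cov_n(A_m^*)$, and that its essential image contains the restriction of every family on the $Z_{i,m+1}$. We use the notation $R'$ of \S\ref{sss.root}.

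For the first claim we drop $m$. The ring $(A^b)'$ is integrally closed in $(A^{\mc{U}})'$. Indeed, an integral element has bounded spectral norms. Its coordinates in the standard basis are then bounded, because the discriminant of that basis is a non-zero constant times a monomial in the $t_j$. Now let $Q_1,Q_2$ be finite \'etale over $(A^b)'$, and let $\psi$ be an algebra map between their base changes to $(A^{\mc{U}})'$. For $y_1\in Q_1$ and $y_2\in Q_2$, the element $\Tr(\psi(y_1)y_2)$ is integral over $(A^b)'$, so it lies in $(A^b)'$. The trace pairing on $Q_2$ is perfect, so $\psi(y_1)\in Q_2$. This proves full faithfulness.

For the second claim, let $Q_i$ be a family of $\Delta$-equivariant finite \'etale $A_{i,m+1}'$-algebras of degree $d$. Choose $A_{i,m+1}$-bases as in Proposition \ref{prop.bounded}, and let $Q$ be the free $A_{m+1}^b$-module that they span. By the first estimate there, $Q$ consists of the families with bounded spectral norms. So $Q$ is a $\Delta$-equivariant $(A_{m+1}^b)'$-algebra. The discriminant of $Q_i$ over $A_{i,m+1}$ is a unit $v_i$ times the $d$th power of the discriminant of $A_{i,m+1}'$. By the second estimate, $v_i$ and $v_i^{-1}$ are bounded, so $(v_i)$ is a unit of $A_{m+1}^b$.

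Let $Q_\infty$ be the base change of $Q$ to the Dedekind domain $A_{\infty,m}$, via Lemma \ref{lem.limit-ring}. It is torsion-free, hence projective, over $A_{\infty,m}'$, and by equivariance it has constant rank $d$. By transitivity of discriminants it is \'etale. Let $P\in\Cov_n(A_m^b)$ be the lift of its base change to $A_m^*$. Then $P$ and $Q\otimes A_m^b$ agree modulo $\mf{n}$. Since $P$ is \'etale and $Q\otimes A_m^b$ is henselian along $\mf{n}$, this identification lifts uniquely to a map $P\to Q\otimes A_m^b$, which is equivariant by uniqueness. Both sides are finite projective over $A_m^b$, so the map is an isomorphism by Nakayama's lemma.
\end{proof}

\begin{corollary}\label{cor.los}
In situation (a), $L$ induces an equivalence from the covers of $(X_{F^*},S_\infty)$ to the families of covers of $(X_{F_i},S_i)$ of bounded degree.
\end{corollary}
\begin{proof}
Take $\varphi$-equivariant objects in Proposition \ref{prop.los}. A $\varphi$-equivariant cover of $Y$ amounts to a cover of a single annulus, with radii $\rho^{q^2}$ and $\rho$, and an isomorphism via $\varphi$ between its two halves. So an equivariant compatible system of families is the same as a family of equivariant covers.
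\end{proof}

\subsection{Finiteness and invariance}

All field extensions in this subsection are complete and algebraically closed. For a point $y$ of a Berkovich spectrum, let $F_y$ be a completed algebraic closure of its residue field. Note that a function to a discrete set is locally constant if, for every ultrafilter converging to a point $y$, it almost everywhere takes the same value as at $y$.

\begin{proposition}\label{prop.finite}
There are finitely many isomorphism classes of covers of $(X,S)$ of each degree. For every extension $F'/F$, base change to $(X_{F'},S)$ is an equivalence on covers.
\end{proposition}
\begin{proof}
An algebraically closed non-trivially valued field is existentially closed in its valued extensions \cite{Robinson}. So $F'$ embeds over $F$, as a valued field, in an ultrapower of $F$. As $|F^\times|$ is dense in $\mathbb{R}_{>0}$, this gives an isometric embedding $F'\to F^*$. Under Corollary \ref{cor.los}, base change from $F$ to $F^*$ sends a cover to the constant family. This is fully faithful, because morphism sets are finite. Every base change functor is faithful, so base change from $F$ to $F'$ is fully faithful.

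Next let $\mc{A}$ be a cover of $(X_{F'},S)$. We claim that $\sigma_1^*\mc{A}\cong\sigma_2^*\mc{A}$ for any two isometric $F$-embeddings $\sigma_1,\sigma_2$ of $F'$ in a third field. By full faithfulness, whether this holds depends only on the resulting point $y$ of the Berkovich spectrum of $F'\widehat{\otimes}_FF'$. If $y_i\to y$ along an ultrafilter, then the two embeddings of $F'$ in the limit of the fields $F_{y_i}$ define the point $y$. So by Corollary \ref{cor.los}, the claim holds at $y$ if and only if it holds at almost all $y_i$. It therefore holds on an open and closed subset, which contains the diagonal point. Since $F$ is algebraically closed, the norm on $F'\widehat{\otimes}_FF'$ is multiplicative \cite[Corollaire 3.14]{Poineau}. This ring thus has no non-trivial idempotents, so its spectrum is connected \cite[\S7.4]{Berkovich}. The claim follows.

Suppose that $\mc{A}_1,\mc{A}_2,\ldots$ are pairwise non-isomorphic covers of $(X,S)$ of the same degree. For a non-principal ultrafilter $\mc{U}$ on $\mathbb{N}$, they correspond to a cover $\mc{A}$ over $F^*$. The two projections $\mathbb{N}^2\to\mathbb{N}$ give two embeddings of $F^*$ in the corresponding field for the product ultrafilter $\mc{U}\otimes\mc{U}$. The two pullbacks of $\mc{A}$ correspond to the families $(\mc{A}_i)_{(i,j)}$ and $(\mc{A}_j)_{(i,j)}$. By the claim, $\mc{A}_i\cong\mc{A}_j$ for almost all $(i,j)$. This is a contradiction, since $i\neq j$ for almost all $(i,j)$.

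Finally, finiteness shows that every family of bounded degree is isomorphic to a constant one. So base change from $F$ to $F^*$ is essentially surjective. As base change from $F'$ to $F^*$ is fully faithful, every cover over $F'$ comes from $F$.
\end{proof}

\subsubsection{}\label{sss.sums}
Fix a finite group $G$ and an irreducible complex character $\chi$. We assume that
\begin{equation}\label{eq.assumption}
\chi=1,\quad\text{or}\quad E\text{ contains a fixed primitive $|G|$th root of unity }\zeta.
\end{equation}
For $S=\{x_1,\ldots,x_s\}$, let $c_j\in\pi_1(X\setminus S)$ generate an inertia group at $x_j$. If $\chi\neq1$, we require $c_j$ to map to $\zeta$ under $\Zhat(1)\to\mu_{|G|}$. Put
\[ n_\chi(S)=\sum_{\rho\colon\pi_1(X\setminus S)\to G}\ \prod_{j=1}^s\chi(\rho(c_j)). \]
Now let $\ell$ be a prime with $\mu_\ell\subseteq E$, and let $t_1,t_2\in P_1$ be linearly independent, with zeros $x_1,x_2$. Let $W$ be the normalization of $X$ in $K((t_1/t_2)^{1/\ell})$. It is a cyclic cover, totally ramified at $x_1$ and $x_2$. Let $w$ be its point over $x_2$, and put
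\[ m_\chi(t_1,t_2)=\sum_{\rho\colon\pi_1(W\setminus\{w\})\to G}\chi(\rho(c_2^\ell)). \]
Both sums are finite and independent of the choice of the $c_j$. Each is $|G|$ times a sum over isomorphism classes of $G$-covers, weighted by $1/|\Aut|$. So each can be computed from the covers of $(X,S)$ of bounded degree, their fiber products and local monodromy, and the object $W$.

\begin{proposition}\label{prop.invariance}
The sum $n_\chi(S)$ depends on $S$ only through $s$. The sum $m_\chi(t_1,t_2)$ is independent of $t_1\in P_1\setminus Et_2$.
\end{proposition}
\begin{proof}
We may move one point at a time. So fix $t_2,\ldots,t_s$, and let $t(u)$ and $t(u')$ be two allowed values of $t_1$. Let $J$ be the arc from $u$ to $u'$ in the Berkovich open unit disc over $F$. For $y\in J$, let $u_y\in F_y$ be the value of the coordinate. An interior point of $J$ is not $F$-rational, so \S\ref{ss.curve}(4) shows that $t(u_y)$ lies in no line $Et_j$ with $j\geq2$. Hence either sum is defined over $F_y$ for $t_1=t(u_y)$. Call its value $f(y)$.

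Suppose $y_i\to y$ along an ultrafilter, and let $F^*$ be the limit of the $F_{y_i}$. Then $F_y$ embeds in $F^*$ with $u_y\mapsto(u_{y_i})$, and $t(u_y)$ is the limit of the $t(u_{y_i})$. We are in situation (a). The equivalence of Corollary \ref{cor.los} preserves fiber products and local monodromy. It also matches the covers $W$, which are given by the same equation. Together with Proposition \ref{prop.finite} for $F^*/F_y$, this gives $f(y)=f(y_i)$ for almost all $i$. So $f$ is locally constant on $J$, hence constant.
\end{proof}

\subsection{Colliding branch points}

We place ourselves in situation (b), so that $S_i$ consists of the $s$ points $\xi=[\epsilon_i\beta_j]$. Let $\Pi=\pi_1(X\setminus\{x\})$. Fix a generator of $\Zhat(1)(C)$, and let $c\in\Pi$ be a corresponding inertia generator. Define the profinite group
\[ \Gamma=\langle\,\Pi,c_1,\ldots,c_s\mid c_1\cdots c_s=c\,\rangle, \]
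which is the free profinite product of $\Pi$ with $s-1$ copies of $\Zhat$. Write $O(\epsilon)\subseteq X^{\ad}$ for the complement of $\{|\xi|<|[\epsilon]|\}$. The opens $O(\epsilon)$ and $D(\epsilon)$ cover $X^{\ad}$ and meet in a circle.

\begin{proposition}\label{prop.collision}
There is an equivalence, compatible with fiber products, between finite $\Gamma$-sets and families $(\mc{A}_i)$ of covers of $(X,S_i)$ of bounded degree. Under it:
\begin{enumerate}
\item the local monodromy at the $j$th point is the action of $c_j$;
\item if $\mc{A}$ is the cover of $(X,\{x\})$ given by the underlying $\Pi$-set, then for each fixed $\epsilon$ we have $\mc{A}_i\cong\mc{A}$ on $O(\epsilon)$ for almost all $i$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose compatible roots of each $\epsilon_i$ in $F$, so that Kummer covers in $\xi$ and in $T$ are identified. By \S\ref{sss.lutke}, a finite $\Gamma$-set is a triple consisting of a cover $\mc{A}$ of $(X,\{x\})$, a cover $\mc{B}$ of $(Z_\infty,S_\infty)$, and an isomorphism between the $\Zhat(1)$-sets that describe $\mc{A}$ near $x$ and $\mc{B}$ near infinity.

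Given a triple, choose $m$ so that $\mc{B}$ is Kummer on $|T|\geq|\varpi|^{-m}$. The functor $L$ commutes with restriction and takes $T^{1/e}$ to $T^{1/e}$. So $L\mc{B}$ is Kummer on the boundary circle of $Z_{i,m}$, and on the annulus between that circle and the boundary of $Z_{i,m'}$ for each $m'>m$. For almost all $i$, the cover $\mc{A}$ is Kummer on $Z_{i,m'}$. Using the given isomorphism, glue $L\mc{B}$ on $Z_{i,m}$ to $\mc{A}$ on $O(\epsilon_i\varpi^{-m})$, and call the result $\mc{A}_i$. It is independent of $m$, restricts to $L\mc{B}$ on every $Z_{i,m'}$, and satisfies (1) and (2).

This functor is fully faithful. Indeed, by Proposition \ref{prop.los}, a morphism between two glued families comes on the discs $Z_{i,m'}$ from a unique morphism $\mc{B}\to\mc{B}'$. Its restriction to $O(\epsilon_i\varpi^{-m})$ extends uniquely to a morphism $\mc{A}\to\mc{A}'$, by \S\ref{sss.kummer}. There are finitely many such morphisms, so we get the same one for almost all $i$. Agreement on the circle says that the two form a morphism of triples.

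Conversely, let $(\mc{A}_i)$ be a family of bounded degree. By Proposition \ref{prop.los}, its restrictions to the $Z_{i,m}$ are $L\mc{B}$ for some $\mc{B}$. For $m$ as above, $\mc{A}_i$ is then Kummer on the boundary of $Z_{i,m}$. Replacing it on $Z_{i,m}$ by that Kummer cover gives a cover of $(X,\{x\})$. By Proposition \ref{prop.finite}, almost all of these covers are isomorphic to a single $\mc{A}$, and almost all of the gluing isomorphisms then coincide. So $(\mc{A}_i)$ comes from a triple.
\end{proof}

There are finitely many $\Gamma$-sets of each cardinality, so for almost all $i$ the sums of \S\ref{sss.sums} for $S_i$ can be computed in $\Gamma$.

\section{Counting via Kummer covers}\label{s.count}

\subsection{Character sums}
We keep $G$ and $\chi$ satisfying \eqref{eq.assumption}, and put $\omega=|G|/\chi(1)$. The orthogonality relations give
\begin{equation}\label{eq.orthogonality}
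\sum_{gg'=h}\chi(g)\chi(g')=\omega\chi(h)\quad\text{and}\quad\sum_{h\in G}\chi(g\,h^{-1}g'h)=\omega\chi(g)\chi(g').
\end{equation}
Define
\[ a_\chi(E)=\frac{1}{|G|\,\omega}\sum_{\rho\colon\Pi\to G}\chi(\rho(c)), \]
which does not depend on $x$ by Proposition \ref{prop.invariance}.

\begin{lemma}\label{lem.punctures}
For any set $S$ of $s\geq1$ closed points, $n_\chi(S)=|G|\,\omega^sa_\chi(E)$.
\end{lemma}
\begin{proof}
By Propositions \ref{prop.invariance} and \ref{prop.collision},
\[ n_\chi(S)=\sum_{\rho\colon\Pi\to G}\ \sum_{g_1\cdots g_s=\rho(c)}\chi(g_1)\cdots\chi(g_s). \]
By \eqref{eq.orthogonality}, the inner sum is $\omega^{s-1}\chi(\rho(c))$.
\end{proof}

Call $E'/E$ a \emph{Kummer step} if it has prime degree $\ell$, with $\mu_\ell\subseteq E$ and $E'=E(\alpha^{1/\ell})$ for some $\alpha\in E^\times$. We allow $\ell=p$.

\begin{proposition}\label{prop.multiplicative}
If $E'/E$ is a Kummer step of degree $\ell$, then $a_\chi(E')=a_\chi(E)^\ell$.
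\end{proposition}
\begin{proof}
Let $t_2\in P_1$ have zero $x$, let $\delta\in P_1\setminus Et_2$, and put $t_{1,i}=t_2+\pi^i\delta$ for $i\in\mathbb{N}$. On a fixed small disc $D(\epsilon)$ and for large $i$, the function $t_{1,i}$ is a unit times an element with reduction $T\in k[T]$, so it has a zero there. The zero of $t_{1,i}$ is therefore cut out by $\xi-[\epsilon_i]$, where $\epsilon_i\neq0$ and $\epsilon_i\to0$. For a non-principal ultrafilter, we are in situation (b) with $\beta_1=1$ and $\beta_2=0$. By Proposition \ref{prop.invariance},
\[ m_\chi(t_{1,i},t_2)=m_\chi(\alpha t_{1,i},t_2). \]
We compute the two sides for almost all $i$ using Proposition \ref{prop.collision}.

On either side, the family of covers $W$ corresponds to a character $\kappa\colon\Gamma\to\mu_\ell$ with $\kappa(c_1)\neq1$. On a fixed $O(\epsilon)$, the function $t_{1,i}/t_2=1+\pi^i\delta/t_2$ has an $\ell$th root for large $i$. So by Proposition \ref{prop.collision}(2) and \S\ref{sss.kummer}, $\kappa|_\Pi$ is trivial on the left side, and on the right side it cuts out $X\otimes_EE'$.

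A cover of $W$ is unramified over $x_1$ exactly when $c_1^\ell$ acts trivially on its $\Gamma$-set. So let $\Gamma_0$ be the kernel of $\kappa$ on the free profinite product $\Pi*\langle c_1\mid c_1^\ell\rangle$. We must sum $\chi(\rho(c_2^\ell))$ over all $\rho\colon\Gamma_0\to G$, where
\[ c_2^\ell=(c_1^{-1}c)^\ell=\prod_{j=1}^{\ell}c_1^{-j}\,c\,c_1^{j}. \]
We describe $\Gamma_0$ by the Kurosh subgroup theorem \cite[\S9.1]{RZ}.

On the left side, $\Gamma_0$ is the free product of the $\ell$ groups $c_1^{-j}\Pi c_1^j$. The set $\Hom(\Pi,G)$ is stable under conjugation, so \eqref{eq.orthogonality} gives
\[ \sum_{\rho_1,\ldots,\rho_\ell}\chi(\rho_1(c)\cdots\rho_\ell(c))=\chi(1)^{1-\ell}\big(|G|\,\omega\,a_\chi(E)\big)^\ell=|G|\,\omega^{2\ell-1}a_\chi(E)^\ell. \]

On the right side, let $\Pi'=\ker(\kappa|_\Pi)$. This is the fundamental group of the curve of $E'$ minus the set $S'$ of $\ell$ points above $x$. Choose $\gamma_j\in\Pi$ with $\kappa(\gamma_j)=\kappa(c_1^j)$ and $\gamma_\ell=1$. Put $h_j=\gamma_j^{-1}c_1^j$ and $c_j'=\gamma_j^{-1}c\gamma_j$. The $c_j'$ are inertia generators at the $\ell$ points of $S'$, and they are normalized as in \S\ref{sss.sums} because $\zeta\in E$ when $\chi\neq1$. The group $\Gamma_0$ is the free product of $\Pi'$ with the free profinite group on $h_1,\ldots,h_{\ell-1}$, and
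\[ c_2^\ell=\prod_{j=1}^\ell h_j^{-1}c_j'h_j,\qquad h_\ell=1. \]
Summing first over the images of the $h_j$, we obtain from \eqref{eq.orthogonality} and Lemma \ref{lem.punctures} the value
\[ \omega^{\ell-1}n_\chi(S')=|G|\,\omega^{2\ell-1}a_\chi(E').\qedhere \]
\end{proof}

\subsection{Proof of the main result}

\begin{lemma}\label{lem.growth}
There is a constant $B$, depending only on $G$, such that for every finite extension $E/\Qp$ containing $\mu_{4p}$,
\[ |G|_p^{[E:\Qp]-1}\leq|\Hom(\Gal_E,G)|\leq B\,|G|_p^{[E:\Qp]}. \]
\end{lemma}
\begin{proof}
Put $N=[E:\Qp]$. For a finite $\Gal_E$-module $M$, Tate's Euler characteristic formula and local duality \cite[\S\S7.2--7.3]{NSW} bound the number of $1$-cocycles:
\[ |Z^1(\Gal_E,M)|=|M|\cdot|H^2(\Gal_E,M)|\cdot|M|_p^N\leq|M|^2|M|_p^N. \]
By induction along the derived series, $|\Hom(\Gal_E,H)|\leq|H|^2|H|_p^N$ for every solvable group $H$. As $\Gal_E$ is prosolvable, summing over the solvable subgroups of $G$ gives the upper bound.

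By Demushkin's theorem \cite[\S7.5]{NSW}, the maximal pro-$p$ quotient of $\Gal_E$ has generators $y_1,\ldots,y_{N+2}$ and a single relation $y_1^{p^f}[y_1,y_2]\cdots[y_{N+1},y_{N+2}]$. Killing $y_1$ and $y_2$ gives the pro-$p$ surface group of genus $N/2$. By Frobenius's formula, this has $|P|\sum_\psi(|P|/\psi(1))^{N-2}\geq|P|^{N-1}$ homomorphisms to a Sylow $p$-subgroup $P$ of $G$, where $\psi$ runs over the irreducible characters of $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.count}]
By Lemma \ref{lem.punctures} with $\chi=1$, the number of homomorphisms is $|G|^{s+1}a_1(E)$. So we must show that the positive real number $a_1(E)$ equals $|G|_p^N$. By Proposition \ref{prop.multiplicative}, we may replace $E$ by any extension reached through a tower of Kummer steps.

Such towers reach $\mu_r$ for every $r$, by induction on $r$. Indeed, $E(\mu_r)/E$ is abelian of degree less than $r$ when $r>1$, so it becomes a tower of Kummer steps once we have adjoined $\mu_\ell$ for all primes $\ell<r$. We may thus assume that $E$ contains the roots of unity of order $4p\cdot|G|!$.

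Now $a_\chi$ is defined for every $\chi$, over $E$ and its finite extensions. The quotient of $\Pi$ by the normal closure of $c$ is $\pi_1(X)=\Gal_E$, and $\sum_\chi\chi(1)\chi$ is the regular character. Hence
\[ |\Hom(\Gal_E,G)|=|G|\sum_\chi a_\chi(E). \]
Let $d=2^jm$ with $j\geq0$ and $1\leq m\leq|G|$. The field $E_d=E(\pi^{1/d})$ is reached by a tower of Kummer steps of total degree $d$, so
\begin{equation}\label{eq.power-sums}
|\Hom(\Gal_{E_d},G)|=|G|\sum_\chi a_\chi(E)^d.
\end{equation}

Put $b_\chi=a_\chi(E)/|G|_p^N$. By \eqref{eq.power-sums} and Lemma \ref{lem.growth}, the first $|G|$ power sums of the numbers $b_\chi^{2^j}$ are bounded independently of $j$. There are at most $|G|$ of these numbers, so by Newton's identities they are the roots of a monic polynomial with bounded coefficients. Thus $b_1^{2^j}$ is bounded, and $b_1\leq1$.

On the other hand, an \'etale cover of a curve restricts to an \'etale cover of the punctured curve. Therefore
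\[ |G|^2a_1(E)^d=|G|^2a_1(E_d)\geq|\Hom(\Gal_{E_d},G)|\geq|G|_p^{dN-1}. \]
Letting $d\to\infty$ gives $b_1\geq1$.
\end{proof}

\subsection{Proofs of the corollaries}

For a finite group $G$, put $h(G)=|G|^{s+1}|G|_p^N$. This function is multiplicative in group extensions.

\begin{proof}[Proof of Corollary \ref{main.structure}]
Write $\Pi_S=\pi_1(X\setminus S)$.

(1) Let $l(\rho)$ be the number of lifts of $\rho\colon\Pi_S\to G/M$. Apply Theorem \ref{main.count} to $G/M$, to $G$ and to $G\times_{G/M}G$. We find that $l$ has mean $h(M)$ and that $l^2$ has mean $h(M)^2$. So $l$ has variance zero.

(2) By M\"obius inversion, the numbers $h(G)$ determine the number of surjections onto each finite group. A profinite group with finitely many open subgroups of each index is determined by its finite quotients \cite[\S16.10]{FJ}.

(3) Put $r=s+1+N$. Taking $G=\mathbb{Z}/p$ shows that $r$ generators are needed. We prove by induction on the order that every finite quotient $G$ of $\Pi_S$ is a quotient of the free group $\Phi$ of rank $r$. Let $M$ be a minimal normal subgroup of $G$, and choose a surjection $\Phi\to G/M$. We compare its lifts with those of the surjection $\Pi_S\to G/M$, which has a surjective lift.

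If $M$ is abelian, then in both cases the non-surjective lifts correspond bijectively to the complements of $M$ in $G$. By (1), there are fewer than $h(M)\leq|M|^r$ complements. So $\Phi\to G/M$ has a surjective lift.

If $M$ is non-abelian, put $H=G/C_G(M)$. Then $M$ is the unique minimal normal subgroup of $H$, and $G=(G/M)\times_{H/M}H$. A lift to $G$ is the same as a lift to $H$ of the induced map to $H/M$. It is surjective exactly when the lift to $H$ is surjective and does not factor through $G/M$. The number of surjective lifts to $H$ that do factor through $G/M$ is the same for $\Phi$ as for $\Pi_S$. By (1) it is less than $h(M)$, and $h(M)\leq|M|^r/2$ because $M$ is not a $p$-group.

Now we use two results that depend on the classification of finite simple groups. A finite group $H$ with a unique minimal normal subgroup $M$ is generated by $r\geq2$ elements whenever $H/M$ is \cite{LM}. In that case, at least half of the $|M|^r$ lifts of a generating $r$-tuple of $H/M$ generate $H$ \cite{DL}. So again $\Phi\to G/M$ has a surjective lift.
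\end{proof}

\begin{proof}[Proof of Corollary \ref{main.free}]
Let $\mf{c}$ be the cardinality of $F$. By \S\ref{ss.curve}, this is also the cardinality of $K$ and of the set of closed points of $X$. We use the criterion of Chatzidakis and Melnikov \cite[\S25.1]{FJ}: a profinite group is free of infinite rank $\mf{c}$ if every surjection from it onto a quotient $G/M$ of a finite group, with $M\neq1$, has exactly $\mf{c}$ surjective lifts to $G$.

Let $\rho\colon\Gal_K\to G/M$ be such a surjection. It has at most $\mf{c}$ lifts, and it is unramified outside some non-empty finite set $S_0$. Let $S_1$ be a set of $d$ further points. By Corollary \ref{main.structure}(1), the number of lifts unramified outside $S_0\cup S_1$ is a positive constant times $|M|^d$. A non-surjective lift has image $H$ with $HM=G$ and $|H\cap M|\leq|M|/2$. By the same result applied to these subgroups $H$, there are $O((|M|/2)^d)$ such lifts. The number of lifts unramified outside $S_0$ does not depend on $d$.

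So for some $d$, every such set $S_1$ admits a surjective lift that is unramified outside $S_0\cup S_1$ and ramified at a point of $S_1$. Disjoint sets $S_1$ give distinct lifts, and there are $\mf{c}$ pairwise disjoint choices.
\end{proof}

\section{The analytic case}\label{s.analytic}

\subsection{The punctured disc}

\begin{lemma}\label{lem.punctured}
A finite \'etale cover of a punctured disc $D(\epsilon)\setminus\{x\}$ is Kummer on some smaller punctured disc.
\end{lemma}
\begin{proof}
Let $V_j$ be the annulus $|[\varpi]|^{j+1}\leq|\xi|\leq|[\varpi]|^j$. Suppose the cover fails to be Kummer on $V_{j_i}$ for a sequence $j_i\to\infty$. Apply Proposition \ref{prop.los} in situation (c), with $\epsilon_i=\varpi^{j_i}$ and a non-principal ultrafilter. The restrictions of our cover come from a finite \'etale cover of the analytic $\mathbb{G}_m$ over $C^*$, which is Kummer by \S\ref{sss.lutke}. So the cover is Kummer on almost all of the $V_{j_i}$, a contradiction.

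Thus the cover is Kummer on $V_j$ for all large $j$. By full faithfulness on the circles $V_j\cap V_{j+1}$ (\S\ref{sss.kummer}), the isomorphisms with Kummer covers can be adjusted one after another so that they glue.
\end{proof}

\subsection{Proof of the existence theorem}

\begin{proof}[Proof of Theorem \ref{main.ret}]
By Lemma \ref{lem.punctured} and \S\ref{sss.kummer}, finite \'etale covers of $X^{\ad}\setminus S$ and their morphisms extend uniquely to covers of $(X^{\ad},S)$. These are equivalent to covers of $(X,S)$, which gives the first assertion.

A Zariski-constructible sheaf on $X^{\ad}$ is finite locally constant away from some finite set $S$ of classical points. Write $j$ for the inclusion of the complement of $S$. Such a sheaf amounts to a local system $\mc{L}$ on the complement together with, for each $x\in S$, a finite module and a map from it to $(j_*\mc{L})_x$. The same description holds on $X$. By the first assertion $\mc{L}$ is algebraic. Since it is Kummer near $x$, the stalk $(j_*\mc{L})_x$ is the module of inertia invariants on both curves. So the data defining the sheaf come from $X$.
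\end{proof}

\begin{thebibliography}{99}

\bibitem{Bartling} S.~Bartling, \emph{Sur la cohomologie \'etale de la courbe de Fargues--Fontaine}, arXiv:2206.14253.

\bibitem{BG} O.~Ben-Bassat and N.~Gropper, \emph{Arithmetic field theory via pro-$p$ duality groups}, preprint, 2025.

\bibitem{Berkovich} V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem{DL} E.~Detomi and A.~Lucchini, \emph{Probabilistic generation of finite groups with a unique minimal normal subgroup}, J. London Math. Soc. 87 (2013), 689--706.

\bibitem{DW} R.~Dijkgraaf and E.~Witten, \emph{Topological gauge theories and group cohomology}, Comm. Math. Phys. 129 (1990), 393--429.

\bibitem{Douady} A.~Douady, \emph{D\'etermination d'un groupe de Galois}, C. R. Acad. Sci. Paris 258 (1964), 5305--5308.

\bibitem{Fargues} L.~Fargues, \emph{$G$-torseurs en th\'eorie de Hodge $p$-adique}, Compos. Math. 156 (2020), 2076--2110.

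\bibitem{FF} L.~Fargues and J.-M. Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).

\bibitem{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem{FJ} M.~D. Fried and M.~Jarden, \emph{Field arithmetic}, third edition, Springer, 2008.

\bibitem{Harbater95} D.~Harbater, \emph{Fundamental groups and embedding problems in characteristic $p$}, Contemp. Math. 186 (1995), 353--369.

\bibitem{Harbater09} D.~Harbater, \emph{On function fields with free absolute Galois groups}, J. Reine Angew. Math. 632 (2009), 85--103.

\bibitem{JK} F.~Jahnke and K.~Kartas, \emph{Beyond the Fontaine--Wintenberger theorem}, J. Amer. Math. Soc. 38 (2025).

\bibitem{Kedlaya} K.~S. Kedlaya, \emph{Simple connectivity of Fargues--Fontaine curves}, arXiv:1806.11528.

\bibitem{LM} A.~Lucchini and F.~Menegazzo, \emph{Generators for finite groups with a unique minimal normal subgroup}, Rend. Sem. Mat. Univ. Padova 98 (1997), 173--191.

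\bibitem{Lutkebohmert} W.~L\"utkebohmert, \emph{Riemann's existence problem for a $p$-adic field}, Invent. Math. 111 (1993), 309--330.

\bibitem{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.

\bibitem{Poineau} J.~Poineau, \emph{Les espaces de Berkovich sont ang\'eliques}, Bull. Soc. Math. France 141 (2013), 267--297.

\bibitem{Pop} F.~Pop, \emph{\'Etale Galois covers of affine smooth curves}, Invent. Math. 120 (1995), 555--578.

\bibitem{RZ} L.~Ribes and P.~Zalesskii, \emph{Profinite groups}, second edition, Springer, 2010.

\bibitem{Robinson} A.~Robinson, \emph{Complete theories}, North-Holland, 1956.

\bibitem{SW} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, Princeton Univ. Press, 2020.

\bibitem{Weinstein} J.~Weinstein, \emph{$\Gal(\overline{\mathbb{Q}}_p/\Qp)$ as a geometric fundamental group}, Int. Math. Res. Not. IMRN (2017), 2964--2997.

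\bibitem{Yamagishi} M.~Yamagishi, \emph{On the number of Galois $p$-extensions of a local field}, Proc. Amer. Math. Soc. 123 (1995), 2373--2380.

\end{thebibliography}

\end{document}
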